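\documentclass[oneside,a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\asc}{\operatorname{Asc}}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}
\newcommand{\bj}{\mathbf j}
\newcommand{\bu}{\mathbf u}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sW}{\mathsf W}
\newcommand{\sU}{\mathsf U}
\newcommand{\sB}{\mathsf B}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Finitary isomorphism of algebraic actions]{Entropy and the Pinsker
factor classify expansive algebraic actions up to finitary isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

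\begin{abstract}
Let $\sX$ be a mixing algebraic $\Zd$-action that is expansive or, more
generally, atoral. We show that $\sX$ is finitarily isomorphic to the product
of its Pinsker factor and a Bernoulli shift. In particular, $\sX$ is
finitarily Bernoulli if and only if it has completely positive entropy. For
$d=2$, two such actions are finitarily isomorphic if and only if they have the
same entropy and algebraically conjugate Pinsker factors.
\end{abstract}
\maketitle

\section{Introduction}

By a {\it system} $\sZ=(Z,\nu,\alpha)$ we mean an action $\alpha$ of $\Zd$ by
homeomorphisms of a compact metrizable space $Z$, together with an invariant
Borel probability measure $\nu$. Its measure-theoretic entropy is $h(\sZ)$. A
Borel map defined on $Z$ is {\sl finitary} if its restriction to some set of
full measure is continuous. A {\sl finitary isomorphism} is an equivariant
measure-preserving map that restricts to a homeomorphism between sets of full
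measure. We write $\sZ_1\cong\sZ_2$ if there is one.

An {\it algebraic $\Zd$-action} is a system $\sX$ in which $X$ is a compact
abelian group with Haar measure and $\Zd$ acts by automorphisms. Groups are
written additively, and $\T=\mathbb R/\mathbb Z$. The character group
$M=\widehat X$ is a module over
$R_d=\mathbb Z[u_1^{\pm1},\dots,u_d^{\pm1}]$, with $\bu^{\bn}$ acting as the
dual of $\alpha(\bn)$, and each countable module $M$ arises in this way from an
action $\sX_M$. The action is {\sl Noetherian} if $M$ is finitely generated.
The elements of $M$ whose annihilator lies in no principal prime ideal form a
submodule $M_0$. For a mixing action, $\sX_0=\sX_{M_0}$ is the Pinsker factor
of $\sX$ (see~\cite{LSW}).

Regard $R_d$ as a subring of the convolution algebra
$\ell^1=\ell^1(\Zd,\mathbb R)$. An irreducible polynomial $p\in R_d$ is
{\sl atoral} if
$$
pv=g\quad\mbox{for some } v\in\ell^1 \mbox{ and some } g\in R_d\setminus pR_d .
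$$
By Lind, Schmidt and Verbitskiy~\cite{LSV}, this holds exactly when the zeros
of $p$ on the unit torus of $\mathbb C^d$ form a set that is empty or has
dimension at most $d-2$. Call an algebraic action {\sl atoral} if it is
Noetherian, has finite entropy, and every principal prime ideal associated with
its dual module is generated by an atoral polynomial. Every expansive action is
atoral, and so is every irreducible polynomial that is not symmetric
(Lemma~\ref{which}).

The topological and measurable classifications of algebraic actions are very
different. Bhattacharya and Ward~\cite{BW} proved that continuous equivariant
maps between connected mixing Noetherian actions of finite entropy are affine,
so that topological conjugacy remembers the whole dual module. Rudolph and
Schmidt~\cite{RS} proved that actions of completely positive entropy are
measurably isomorphic to Bernoulli shifts, so that measurable conjugacy
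remembers only one number. Finitary isomorphism lies between the two. In their
survey of the classification problem, Miles, Staines and Ward~\cite{MSW}
describe it as in some ways the most natural equivalence, but one about which
little is known, and they ask when a group automorphism is finitarily
Bernoulli.

Keane and Smorodinsky showed that entropy is a complete finitary invariant for
Bernoulli shifts~\cite{KS1} and for mixing Markov shifts~\cite{KS2}. Through
Markov partitions this covers hyperbolic toral automorphisms. Lind~\cite{L2}
verified a necessary condition for all ergodic group automorphisms. For $d\ge2$
there is no comparable theory of Markov partitions. Homoclinic points give
symbolic covers~\cite{ES,LS1}, and for certain special polynomials they give
explicit isomorphisms with Bernoulli shifts~\cite{LS2}. Moreover, measurable
Bernoullicity does not imply the finitary statement, even for Markov random
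fields~\cite{BS}, and neither does being a finitary factor of a Bernoulli
shift~\cite{G}.

Our main result shows that, for atoral actions, the positive entropy part loses
all of its rigidity once a null set of discontinuities is allowed.

\begin{theorem}\label{main}
Let $\sX$ be a mixing atoral algebraic $\Zd$-action, and let $\sB$ be a
Bernoulli $\Zd$-shift on a finite alphabet with $h(\sB)=h(\sX)$. Then $\sX$ is
finitarily isomorphic to $\sX_0\times\sB$.
\end{theorem}

\begin{corollary}\label{class}
Let $\sX$ and $\sY$ be mixing atoral algebraic $\Zd$-actions.
\begin{enumerate}
\item $\sX$ is finitarily isomorphic to a Bernoulli shift if and only if it has
completely positive entropy.
\item $\sX\cong\sY$ if and only if $h(\sX)=h(\sY)$ and $\sX_0\cong\sY_0$.
\item If $d=2$, then the following are equivalent: $\sX$ and $\sY$ are
finitarily isomorphic; they are measurably isomorphic; they have the same
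entropy and $\sX_0$, $\sY_0$ are algebraically conjugate.
\end{enumerate}
\end{corollary}

\begin{example}
Let $\sX$ be the shift action on
$$
\{x\in\T^{\mathbb Z^2}\mid x_{m,n}+x_{m+1,n}+x_{m,n+1}=0
\mbox{ for all } m,n\},
$$
the example used in~\cite{BW} to contrast the two classifications, and let
$\sY$ be the inverse action on the same group. The dual modules are $R_2/(p)$
and $R_2/(p^*)$, where $p=1+u_1+u_2$ and $p^*=1+u_1^{-1}+u_2^{-1}$. There is no
non-zero homomorphism between them, so by~\cite{BW} every continuous
equivariant map $\sX\to\sY$ is constant. Neither action is expansive, but both
are atoral. By Theorem~\ref{main} they are finitarily isomorphic to each other
and to a Bernoulli shift.
\end{example}

\begin{example}
For $d\ge2$ the polynomial $2d-\sum_i(u_i+u_i^{-1})$ has a single zero on the
unit torus. Hence the group of $\T$-valued harmonic functions on $\Zd$ is
finitarily Bernoulli.
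\end{example}

The next example marks the limit of the method.

\begin{example}
The polynomial $u_1+u_1^{-1}+u_2+u_2^{-1}-1$ vanishes on a curve in the unit
torus. The corresponding action has completely positive entropy but no non-zero
summable homoclinic point~\cite{LSV}. Theorem~\ref{main} says nothing about
such toral polynomials, which for $d=1$ include those of the quasihyperbolic
toral automorphisms.
\end{example}

The proof has three parts. Section~\ref{sstable} shows that $\sX$ and $\sX_0$
become finitarily isomorphic after multiplication by a Bernoulli shift of
infinite entropy. This combines the splitting of group extensions, as in
Lind~\cite{L1}, with sampling along growing finite clusters, as in
Spinka~\cite{Sp}. Section~\ref{sdigits} finds exactly independent binary digits
inside $\sX$. The obstacle is that a homoclinic point of a connected group has
infinite support, so changing one digit disturbs all the others; a nonlinear
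change of coordinates removes this disturbance. Section~\ref{scancel} uses the
digits to cancel the auxiliary shift. The alternation there follows the pattern
of~\cite{KS1}, and its economical use of randomness is in the spirit of
Meyerovitch and Spinka~\cite{MS}.

\section{Algebraic $\Zd$-actions}

We use three standard facts. A Noetherian action has finite entropy if and only
if its dual module is a torsion module~\cite[Lemma~2.2]{BW}. If no associated
prime of a Noetherian module is principal, then the action has zero
entropy~\cite{LSW}; in particular $h(\sX_0)=0$. An action is expansive if and
only if it is Noetherian and no associated prime has a common zero on the unit
torus~\cite[\S6]{S}.

\begin{lemma}\label{which}
Let $p\in R_d$ be irreducible and put $p^*(\bu)=p(\bu^{-1})$. If $p$ has no
zero on the unit torus, or if $p$ does not divide $p^*$, then $p$ is atoral. In
particular, expansive actions are atoral.
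\end{lemma}

\begin{proof}
In the first case $1/p\in\ell^1$ by Wiener's lemma. In the second, put
$g=(p^*)^k$. On the unit torus $|p^*|=|p|$, so the derivatives of $g/p$ of order
$j$ are $O(|p|^{k-1-j})$. For large $k$ the function $g/p$ therefore extends by
zero to a $C^d$ function, whose Fourier coefficients are real and summable.
\end{proof}

Atorality enters the proof only through the next result.

\begin{proposition}\label{theta}
If $\sX_M$ is atoral, then for some $r\ge1$ there is a module homomorphism
$\theta:M\to(\ell^1/R_d)^r$ with kernel $M_0$.
\end{proposition}

\begin{proof}
Since $M$ is a torsion module, the principal primes in its support are minimal,
and so belong to the finite set $\asc(M)$. The submodule $M_0$ is the kernel of
the map from $M$ to the sum of its localizations at these primes. The
localization of $R_d$ at $(p)$ is a discrete valuation ring, so $M_{(p)}$ is a
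finite sum of modules $(R_d)_{(p)}/(p^k)$. Clearing denominators gives a
homomorphism
$$
M\longrightarrow R_d/(p_1^{k_1})\oplus\dots\oplus R_d/(p_r^{k_r})
$$
with kernel $M_0$, where each $p_i$ is atoral.

It remains to embed $R_d/(p^k)$ in $\ell^1/R_d$. Let $pv=g$ with $v\in\ell^1$
and $p\nmid g$, and send $a$ to $av^k$. If $av^k=b\in R_d$, then $ag^k=bp^k$,
so $p^k$ divides $a$. Conversely $p^kv^k=g^k\in R_d$.
\end{proof}

For $t\in\T^k$ let $|t|$ be the largest distance of a coordinate from $0$. A
point $w\in X$ is {\sl summable} if $\sum_{\bn}|w(\bu^{\bn}a)|<\infty$ for all
$a\in M$.

\begin{lemma}\label{homoclinic}
If $\sX_M$ is atoral and $M\ne M_0$, then $X$ has a non-zero summable point.
\end{lemma}

\begin{proof}
Choose a non-zero component $\theta_i$ of $\theta$, and let $w(a)\in\T$ be the
coefficient of $\theta_i(a)$ at the origin. The values $w(\bu^{\bn}a)$ are the
coefficients of $\theta_i(a)$ modulo $1$. They are summable, and they all
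vanish only if $\theta_i(a)=0$.
\end{proof}

\section{Finitary maps}

Compositions and countable products of finitary isomorphisms are finitary
isomorphisms. An {\sl observable} is a finitary function with finitely many
values, and a set is {\sl regular} if its indicator is an observable. Each
level set of an observable agrees with an open set up to a null set. Sets with
null boundary are regular, so the regular sets form an invariant algebra that
is dense in the measure algebra.

Let $\I=[0,1]$ with Lebesgue measure, and let $\sU$ be the shift on
$\I^{\Zd}$ with the product measure.

\begin{lemma}\label{interval}
Let $K$ be a compact metric space with a non-atomic probability measure. Then
there is a measure-preserving homeomorphism between subsets of full measure of
$K$ and $\I$.
\end{lemma}

\begin{proof}
Take refining finite partitions of $K$ into sets with null boundary, with
diameters tending to zero, and discard the null cells. The measures of the
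cells also tend to zero. Assign to the cells nested intervals whose lengths are
their measures. Almost every point of $K$ determines a nested sequence of
intervals, hence a number. Every number other than an endpoint determines a
nested sequence of cells, whose closures meet in one point. These two maps are
continuous where defined, preserve measure, and are mutually inverse almost
everywhere.
\end{proof}

Applying the lemma at each site gives $\sU\cong\sU^{\mathbb N}$, and
$\sB\times\sU\cong\sU$ for every Bernoulli shift $\sB$ on a compact metric
alphabet.

A mixing system whose measure is not a point mass is essentially free. Free
systems satisfy the Rokhlin lemma~\cite{KW}: for every cube $T\subset\Zd$ and
$\delta>0$ there is a set $F$ whose translates $\alpha(\bn)F$, $\bn\in T$, are
disjoint and cover measure greater than $1-\delta$. The set $F$ can be taken
regular. Indeed, approximate it closely by a regular set $F'$, and remove from
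$F'$ its translates by the non-zero elements of $T-T$.

Let $\sZ$ be a system, $E\subset Z$ a regular set, and $q\ge2$. Call the site
$\bn$ {\sl active} for $z$ if $\alpha(\bn)z\in E$. The {\sl digit extension}
$\sZ[E,q]$ is the system on $Z\times\{0,\dots,q\}^{\Zd}$ in which, given $z$,
the active sites carry independent digits, uniform on $\{1,\dots,q\}$, and the
other sites carry $0$. Thus
\begin{equation}\label{entropy}
h(\sZ[E,q])=h(\sZ)+\nu(E)\log q .
\end{equation}
If $E'\subset E$ is regular, then $\sZ[E,q]$ is the digit extension of
$\sZ[E',q]$ along $E\setminus E'$. Lemma~\ref{interval}, applied at each active
site, gives
\begin{equation}\label{absorb}
\sZ[E,q]\times\sU\cong\sZ\times\sU .
\end{equation}

Distances in $\Zd$ are measured in the supremum norm. For $\rho\ge1$, the
{\sl $\rho$-clusters} of a subset of $\Zd$ are its connected components when
points at distance at most $\rho$ are joined.

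\begin{lemma}\label{clusters}
For each $\rho\ge1$ there are random sets
$\emptyset=A_0\subset A_1\subset\cdots$ of $\Zd$, each an equivariant finitary
function of a point of $\sU$, such that almost surely $\bigcup_jA_j=\Zd$ and
the $\rho$-clusters of each $A_j$ have bounded diameter.
\end{lemma}

\begin{proof}
Use $\sU\cong\sU^{\mathbb N}$. Suppose that the clusters of $A_{j-1}$ have
diameter at most $D$, and put $L=D+\rho$. Call $\bn$ a centre if the $j$th copy
of $\sU$ attains its maximum over the ball of radius $10L$ about $\bn$ at
$\bn$. Let $A_j$ be the union of $A_{j-1}$ and the balls of radius $L$ about
the centres. Centres are more than $10L$ apart, so each new cluster consists of
one ball and the old clusters within $\rho$ of it, and has diameter at most
$4L$. A given site lies in one of the balls with probability at least
$10^{-d}$, independently for different $j$.
\end{proof}

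\section{Stable isomorphism}\label{sstable}

\begin{proposition}\label{stable}
If $\sX$ is atoral, then $\sX\times\sU\cong\sX_0\times\sU$.
\end{proposition}

\begin{proof}
With $\theta$ as in Proposition~\ref{theta}, define
$$
N=\{(a,v)\in M\times(\ell^1)^r\mid\theta(a)=v+R_d^r\}.
$$
There is an exact sequence $0\to R_d^r\to N\to M\to0$, so $N$ is finitely
generated. The map $\iota(a,v)=v$ has kernel $M_0\times\{0\}$, which we
identify with $M_0$. Let $\sY=\sX_N$. We show that $\sY\cong\sX\times\sU$ and
that $\sY\times\sU\cong\sX_0\times\sU$.

By duality, $X$ is a subgroup of $Y$ with quotient $(\T^r)^{\Zd}$. For $t$ in
this quotient let $\tilde t$ be the lift with coordinates in $[0,1)$, and
define $s(t)\in Y$ by
$$
s(t)(a,v)=\sum_{\bn\in\Zd}v_{\bn}\cdot\tilde t_{\bn}\pmod1 .
$$
Then $s$ is an equivariant section of the quotient map. Since $v$ is summable,
$s$ is continuous at every $t$ with no zero coordinate. The bijection
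$(x,t)\mapsto x+s(t)$ takes the product of the Haar measures to Haar measure,
and it is finitary in both directions. Hence $\sY\cong\sX\times\sU$.

Choose a non-zero $f\in R_d$ that annihilates $M$. Then $f\iota$ maps $N$ into
$R_d^r$. Multiplication by $f$ is injective on $\ell^1$, because the zeros of
$f$ are nowhere dense in the unit torus. So the kernel of $f\iota$ is $M_0$.
Let $b_1,\dots,b_k$ generate $N$, and choose $\rho\ge1$ so that each
$f\iota(b_i)$ is supported in $[-\rho,\rho]^d$. For $S\subset\Zd$ let $N(S)$ be
the subgroup generated by $M_0$ and the elements $\bu^{\bn}b_i$ with
$\bn\in S$. The image of $N(S)$ under $f\iota$ is supported within $\rho$ of
$S$.

Take sets $A_j$ from Lemma~\ref{clusters}, with $2\rho$ in place of $\rho$, and
fix a realization. Distinct clusters give disjoint supports, so
\begin{equation}\label{direct}
N(A_j)/N(A_{j-1})=\bigoplus_C N(C)/N(C\cap A_{j-1}),
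\end{equation}
where $C$ runs over the clusters of $A_j$.

We attach a label to each pair $(\bn,i)$. For a cluster $C$ of $A_j$, list the
elements $b=\bu^{\bn}b_i$ with $\bn\in C\setminus A_{j-1}$ in the lexicographic
order of $(\bn,i)$. Let $N_b$ be generated by $N(C\cap A_{j-1})$ and the
earlier entries of the list, and let $m$ be the order of $b$ in $N/N_b$. For
$y\in Y$ the label of $(\bn,i)$ is
$$
y(b)\in\T\quad\mbox{if } m=\infty,\qquad
y(b)-\tfrac1m\widetilde{y(mb)}\in\tfrac1m\mathbb Z/\mathbb Z
\quad\mbox{if } m<\infty .
$$
Given the restriction of $y$ to $N_b$, the label parametrizes the possible
values of $y(b)$ bijectively, and it is uniformly distributed.
By~\eqref{direct}, the restrictions of $y$ to the groups $N(C)$ are
conditionally independent given its restriction to $N(A_{j-1})$. It follows by
induction on $j$ that $y$ corresponds bijectively to $y|_{M_0}\in X_0$ together
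with its labels, and that under Haar measure all of these are independent and
uniform.

Each label is computed from finitely many values of $y$. Conversely, each
$y(b)$ is computed from finitely many labels and finitely many values of
$y|_{M_0}$. The only possible discontinuities come from the lifts
$\widetilde{y(mb)}$. If $mb$ has infinite order in $N$, then $y(mb)=0$ is a
null event. If it has finite order, then $y(mb)$ takes finitely many values and
the lift is continuous.

Now let the realization vary. The cluster $C$, and the earlier sets inside it,
are almost everywhere locally constant. Finally, use Lemma~\ref{interval} to
merge the $k$ labels at each site with an independent uniform variable at that
site into a single uniform variable. The construction is equivariant, and gives
$\sY\times\sU\times\sU\cong\sX_0\times\sU\times\sU$.
\end{proof}

\section{Independent digits}\label{sdigits}

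In this section $\sX$ is a Noetherian action with a non-zero summable point
$w$. A choice of $k$ generators of $\widehat X$ embeds $X$ as a shift-invariant
subgroup of $G=(\T^k)^{\Zd}$, and then $\sum_{\bn}|w_{\bn}|<\infty$. For
$t\in G$ write
$$
(t^{\bm})_{\bn}=t_{\bn-\bm},\qquad
\|t\|_S=\sup_{\bn\in S}|t_{\bn}|,\qquad \|t\|=\|t\|_{\Zd}.
$$
For $\bm\ne0$ the numbers $\|w-w^{\bm}\|$ are positive, and they tend to
$\|w\|$ as $\bm\to\infty$. So there is $\eta>0$ such that all of them, and
$\|w\|$, are at least $10\eta$. Given $R\in\mathbb N$, let $Q=[-R,R]^d$ and
$Q'=[-10R,10R]^d$. We first find a pattern on $Q'\setminus Q$ that cannot
overlap its own translates.

\begin{lemma}\label{marker}
For all large $R$ there is $z\in X$ with the following property. Whenever
$0<|\bm|\le11R$, there is a site $\bj$ lying in both $Q'\setminus Q$ and
$\bm+(Q'\setminus Q)$ with $|z_{\bj}-z_{\bj-\bm}|\ge5\eta$.
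\end{lemma}

\begin{proof}
Choose $r\ge1$ with $\sum_{|\bn|>r}|w_{\bn}|<\eta$, and let $L=8r+1$. For a set
$\Sigma\subset L\Zd$ put $z=\sum_{\bn\in\Sigma}w^{\bn}\in X$.

Suppose that $\bn\in\Sigma$ and $\bn\notin\Sigma+\bm$. We claim that
$|z_{\bj}-z_{\bj-\bm}|\ge5\eta$ for some $\bj$ within $3r$ of $\bn$. At these
sites $z$ differs from $w^{\bn}$ by less than $\eta$. At most one point $\bn'$
of $\Sigma+\bm$ lies within $4r$ of $\bn$, and at the same sites $z^{\bm}$
differs by less than $\eta$ from $w^{\bn'}$, or from $0$ if there is no such
point. If $\bn'$ exists and $|\bn'-\bn|\le2r$, take $\bj$ where
$|w^{\bn}-w^{\bn'}|$ is largest; this is within $r$ of $\bn$ or of $\bn'$.
Otherwise take $\bj$ where $|w^{\bn}|$ is largest. The claim follows in each
case.

Now put each point of $L\Zd$ in $\Sigma$ independently with probability
$\frac12$. For $0<|\bm|\le11R$, the intersection of $Q'\setminus Q$ and
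$\bm+(Q'\setminus Q)$ contains a cube of side $R$. We can choose at least
$cR^d$ points $\bn\in L\Zd$ whose $3r$-neighbourhoods lie in this cube and for
which the pairs $\{\bn,\bn-\bm\}$ are disjoint, where $c>0$ depends only on $L$
and $d$. The events $\{\bn\in\Sigma,\ \bn-\bm\notin\Sigma\}$ are independent
and have probability at least $\frac14$. So the required property fails for
some $\bm$ with probability at most $(23R)^d(3/4)^{cR^d}$, which is less than
$1$ for large $R$.
\end{proof}

\begin{proposition}\label{digits}
There are a system $\sZ$ and a regular set $E\subset Z$ with $0<\nu(E)<1$ such
that $\sX\cong\sZ[E,2]$.
\end{proposition}

\begin{proof}
Write $w=w'+v$, where $w'$ agrees with $w$ on $Q$ and vanishes elsewhere, and
$v$ is the smallest real lift of the remainder. Fix $R$ so large that
Lemma~\ref{marker} applies, $\|w'\|\ge10\eta$, and
$\sum_{\bn}|v_{\bn}|\le\eta/4$.

Call a site $\bn$ {\sl marked} for $t\in G$ if
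$\|t^{-\bn}-z\|_{Q'\setminus Q}\le2\eta$. By Lemma~\ref{marker}, distinct
marked sites are more than $11R$ apart. So for marked $\bn$ the set $\bn+Q$
misses the window $\bn'+Q'$ of every other marked site $\bn'$. This gives the
following stability property.
\begin{itemize}
\item[($*$)] Changing $t$ arbitrarily on the sets $\bn+Q$, for any collection
of marked sites $\bn$, does not change the set of marked sites.
\end{itemize}
Indeed, marked sites remain marked. Hence the other sites within $11R$ of them
remain unmarked, and the windows of all remaining sites are untouched.

Put
$$
D_i(t)=\|t-z-iw'\|_{Q'}\quad(i=0,1),\qquad
\phi(t)=\max\{0,\min\{1,2-D_1(t)/\eta\}\},
$$
and define $\Phi:G\to G$ by
$$
\Phi(t)=t+\sum_{\bn\in\Zd}\phi(t^{-\bn})\,v^{\bn}\pmod 1 .
$$
The function $\phi$ is Lipschitz with constant $1/\eta$ for the complete metric
$\|\cdot\|$. So for each $x\in G$ the map
$t\mapsto x-\sum\phi(t^{-\bn})v^{\bn}$ is a contraction with constant
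$\frac14$. Thus $\Phi$ is a bijection. It is equivariant and continuous in the
product topology, so it is a homeomorphism, and $\|\Phi(t)-t\|\le\eta/4$.

For $x\in X$ let $t=\Phi^{-1}(x)$. Choose $\eta'\in(\eta/2,\eta)$ such that the
events $D_i(t)=\eta'$ are null. Say that $\bn$ is {\sl active} for $x$, with
digit $\xi_{\bn}(x)=i$, if $D_i(t^{-\bn})<\eta'$. The digit is well defined
since $\|w'\|\ge10\eta$. Active sites are marked, and satisfy
$\phi(t^{-\bn})=\xi_{\bn}(x)$. The origin is active on a neighbourhood of $z$,
hence with positive probability, and it cannot be active with probability one.

Choose new digits $\xi'_{\bn}\in\{0,1\}$ at the active sites. Put
$\epsilon_{\bn}=\xi'_{\bn}-\xi_{\bn}(x)$ there and $\epsilon_{\bn}=0$
elsewhere, and let $t'=t+\sum\epsilon_{\bn}(w')^{\bn}$. By ($*$), $t'$ has the
same marked sites as $t$. At an active site,
$$
D_{\xi'_{\bn}}\bigl((t')^{-\bn}\bigr)=D_{\xi_{\bn}(x)}(t^{-\bn}).
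$$
At the other marked sites the window is unchanged. At unmarked sites both
$D_i$ exceed $2\eta$ and $\phi$ vanishes. Therefore
$\phi((t')^{-\bn})=\phi(t^{-\bn})+\epsilon_{\bn}$ for every $\bn$, and
$$
\Phi(t')=x+\sum_{\bn}\epsilon_{\bn}w^{\bn}\in X .
$$
We conclude that $x+\sum\epsilon_{\bn}w^{\bn}$ has the same active sites as
$x$, and has digits $\xi'$.

Let $x^\flat=x-\sum\xi_{\bn}(x)w^{\bn}$, summed over the active sites. Let
$\sZ$ be the space $X$ with the distribution $\nu$ of $x^\flat$, and let $E$ be
the set where the origin is active. By the preceding paragraph, almost every
$x^\flat$ avoids the thresholds $D_i=\eta'$, so $E$ is regular for $\nu$. The
map $x\mapsto(x^\flat,\xi(x))$ is equivariant and finitary, and it has the
continuous inverse $x=x^\flat+\sum\xi_{\bn}w^{\bn}$.

The involution of $X$ that changes the digit at $\bn$ when $\bn$ is active, and
is the identity otherwise, is piecewise a translation. It therefore preserves
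Haar measure, and it also preserves $x^\flat$. So, given $x^\flat$, the law of
the digits is invariant under changing any one of them. Hence the digits are
independent and uniform.
\end{proof}

\section{Cancellation}\label{scancel}

Suppose that $\sZ$ is a factor of some measure-preserving system, and that $P$
is a function with finitely many values on the larger system. Write
$h(P\mid\sZ)$ for the entropy of the process generated by $P$ relative to
$\sZ$. Say that $P$ is {\sl $\epsilon$-decided by $\sZ$} if there is an
observable $\widehat P$ on $Z$, allowed to take an extra value $*$, such that
$$
\nu(\widehat P=*)\le\epsilon,\qquad
P=\widehat P\mbox{ almost surely on }\{\widehat P\ne*\}.
$$
If this holds for every $\epsilon>0$, then $P$ agrees almost surely with an
observable on $Z$. To see this, take $\widehat P_j$ for $\epsilon=1/j$. On a
set of full measure these are continuous, they agree wherever they differ from
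$*$, and they are not all equal to $*$. Their common value is locally constant
on that set.

\begin{lemma}\label{step}
Let $\sZ$ be ergodic and free, let $E\subset Z$ be regular, and let $P$ be an
observable on $\sZ\times\sU$ with
$$
h(P\mid\sZ)<\nu(E)\log q .
$$
For every $\epsilon>0$ there is a finitary isomorphism
$\Theta:\sZ[E,q]\times\sU\to\sZ\times\sU$, commuting with the projections to
$Z$, such that $P\circ\Theta$ is $\epsilon$-decided by $\sZ[E,q]$.
\end{lemma}

\begin{proof}
Let $\delta>0$ be small. The level sets of $P$ are open up to null sets. So a
set of measure at least $1-\delta$ is a finite union of products $O\times V$ on
each of which $P$ is almost surely constant, where $O$ is regular and $V$ is a
product of intervals restricting only the coordinates in some $[-\rho,\rho]^d$.
Let $P'$ take these constant values on this union, and the value $*$ elsewhere.
Let $P''$ be the observable on $Z$ that records membership of the sets $O$. The
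process $P'$ is determined by $P$ and the indicator of a set of measure at most
$\delta$. So for small enough $\delta$ there are numbers
$$
h(P'\mid\sZ)<\gamma<\gamma'<\nu(E)\log q .
$$

Let $T$ be a large cube, and let $T^\circ$ be the set of sites whose
$\rho$-neighbourhood lies in $T$. The {\sl name} of $(z,u)$ is the restriction
of the process $P'$ to $T^\circ$. It is a function of $u|_T$ and of the values
of $P''$ on $T^\circ$. Consequently
$h(P'\mid\sZ)=h(P'\vee P'')-h(P'')$.

Call a name {\sl heavy} for $z$ if its conditional probability given $z$ is at
least $e^{-\gamma|T|}$. Call $z$ {\sl good} if its heavy names have total
conditional probability at least $1-\delta$, and the number $\kappa$ of active
sites in $T$ satisfies $q^\kappa\ge e^{\gamma'|T|}$. The good points form a
regular set. Apply the Shannon--McMillan theorem to $P'\vee P''$ and to $P''$,
and the ergodic theorem to $E$. For $T$ large enough, the good set has measure
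at least $1-\delta$, and also
$$
|T^\circ|\ge(1-\delta)|T|,\qquad
(e^{\gamma|T|}+1)e^{-\gamma'|T|}\le\delta .
$$

Take a regular Rokhlin base for $T$ and $\delta$. Its translates by elements of
$T$ are disjoint, so one of them meets the bad points in measure at most
$\delta/|T|$. Let $F$ be the good part of this translate. The {\sl tiles} of
$z$ are the cubes $\bm+T$ with $\alpha(\bm)z\in F$. They are disjoint, and they
cover the origin with probability at least $1-2\delta$.

For good $z$ we define a map $\{1,\dots,q\}^\kappa\times\I^T\to\I^T$. Use
Lemma~\ref{interval} to identify the source with $\I$ so that the $q^\kappa$
digit strings correspond to consecutive intervals. Use it again to identify the
target with $\I$ so that the level sets of the name correspond to consecutive
intervals, the heavy names coming first. The composite preserves measure and is
a homeomorphism off null sets. It can be chosen to depend only on the finitely
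many values of $P''$ and of the indicator of $E$ along $T$.

Call a digit string {\sl decisive} if its interval lies inside the interval of
a single name. There are at most $e^{\gamma|T|}$ heavy names. So the strings
that are not decisive have total probability at most
$$
\delta+(e^{\gamma|T|}+1)q^{-\kappa}\le2\delta .
$$

Define $\Theta$ by applying this map on every tile, and by merging the digit
with $u_{\bn}$, as in~\eqref{absorb}, at each active site $\bn$ outside the
tiles. Given $z$, this is a product of measure-preserving maps on disjoint
finite sets of sites. The tiles and the maps are almost everywhere locally
constant in $z$. So $\Theta$ is a finitary isomorphism.

If the origin lies in $\bm+T^\circ$ for a tile $\bm+T$ with a decisive string,
let $\widehat P$ be the entry at the origin of the corresponding name.
Otherwise let $\widehat P=*$. This is an observable on $\sZ[E,q]$, and it
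agrees with $P\circ\Theta$ whenever it differs from $*$. The value $*$ arises
from the tiling with probability at most $3\delta$, from the strings with
probability at most $2\delta$, and from $P'$ with probability at most $\delta$.
Take $\delta\le\epsilon/6$.
\end{proof}

\begin{proposition}\label{cancel}
For $i=1,2$ let $\sW_i=\sZ_i[E_i,q_i]$ be mixing, where $\nu_i$ is not a point
mass and $\nu_i(E_i)>0$. Suppose that
$$
\sZ_1\times\sU\cong\sZ_2\times\sU,\qquad
h(\sZ_1)+h(\sZ_2)<h(\sW_1)=h(\sW_2)<\infty .
$$
Then $\sW_1\cong\sW_2$.
\end{proposition}

\begin{proof}
Let $h$ be the common entropy of $\sW_1$ and $\sW_2$. The measures $\nu_i$ are
non-atomic, so there are regular sets
$\emptyset=E_i^0\subset E_i^1\subset\dots\subset E_i$ whose measures are less
than $\nu_i(E_i)$ and tend to it. Put $\sW_i^j=\sZ_i[E_i^j,q_i]$. These systems
are free and mixing, and their inverse limit is $\sW_i$. By~\eqref{entropy},
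their entropies are less than $h$ and tend to $h$.

A finitary isomorphism $\Psi:\sW_1^j\times\sU\to\sW_2^k\times\sU$ induces a
joining $\lambda$ of $\sW_1^j$ and $\sW_2^k$, by forgetting the two copies of
$\sU$. Call $\Psi$ {\sl admissible} if $h(\lambda)<h$. By hypothesis there is
an admissible isomorphism with $j=k=0$.

Let $\Psi$ be admissible, let $P_0$ be an observable on $\sW_2^k$, and let
$\epsilon>0$. We claim that for some $j'>j$ there is an admissible isomorphism
$\sW_1^{j'}\times\sU\to\sW_2^k\times\sU$ whose joining $\lambda'$ projects to
$\lambda$, and under which $P_0$ is $\epsilon$-decided by $\sW_1^{j'}$.

Since $h(\lambda)<h$, we may choose $j'>j$ with $h(\lambda)<h(\sW_1^{j'})$.
Then every observable $P$ on $\sW_2^k$ satisfies
$$
h(P\circ\Psi\mid\sW_1^j)\le h(\lambda)-h(\sW_1^j)
<\nu_1(E_1^{j'}\setminus E_1^j)\log q_1 .
$$
Put $\tau=h-h(\sW_1^{j'})>0$. Choose an observable $P$ that refines $P_0$ and
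has $h(\sW_2^k)-h(P)<\tau/2$. Let $|P|$ be its number of values, and choose
$\epsilon'\le\epsilon$ with $\epsilon'\log|P|<\tau/2$. Apply Lemma~\ref{step}
to $\sW_1^j$, the set $E_1^{j'}\setminus E_1^j$, the observable $P\circ\Psi$
and $\epsilon'$, obtaining $\Theta$. The joining $\lambda'$ of
$\Psi\circ\Theta$ projects to $\lambda$, because $\Theta$ commutes with the
projections to $\sW_1^j$. Under $\lambda'$, $P$ is $\epsilon'$-decided by
$\sW_1^{j'}$, so
$$
h(\lambda')\le h(\sW_1^{j'})+\epsilon'\log|P|+h(\sW_2^k)-h(P)<h .
$$
This proves the claim. Applied to $\Psi^{-1}$, it also holds with the indices
$1$ and $2$ exchanged.

For each $i$ and $j$, fix a sequence of observables on $\sW_i^j$ given by
partitions whose diameters tend to zero. Apply the claim alternately on the two
sides, with $\epsilon\to0$, in such a way that each of these countably many
observables is treated infinitely often. The resulting joinings are consistent,
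so they define a joining $\lambda_\infty$ of $\sW_1$ and $\sW_2$. The property
of being $\epsilon$-decided depends only on the joining, and it persists under
extension. So under $\lambda_\infty$ each chosen observable on $\sW_2^j$ agrees
almost surely with an observable on $\sW_1$. Hence, for each $j$, the point of
$\sW_2^j$ is almost surely a finitary function of the point of $\sW_1$.

The symbol of $\sW_2$ at a site $\bn$ equals that of $\sW_2^j$ on the regular
set where $\alpha(\bn)z\notin E_2\setminus E_2^j$. These sets increase to a set
of full measure. So $\lambda_\infty$ is the graph of a finitary map
$\sW_1\to\sW_2$. By symmetry its inverse is finitary too.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{main}]
If $M=M_0$, then $\sX=\sX_0$ has zero entropy and there is nothing to prove.
Otherwise, Lemma~\ref{homoclinic} and Proposition~\ref{digits} give
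$\sX\cong\sZ_1[E_1,2]$ with $0<\nu_1(E_1)<1$. In particular $h(\sZ_1)<h(\sX)$.

Let $H(s)=-s\log s-(1-s)\log(1-s)$. For large $q$ the equation
$$
H(s)+s\log q=h(\sX)
$$
has a solution $s\in(0,\frac12)$, and $s\to0$ as $q\to\infty$. Fix $q$ so large
that $H(s)<h(\sX)-h(\sZ_1)$. Let $\sZ_2$ be the product of $\sX_0$ with the
Bernoulli shift with weights $(1-s,s)$, and let $E_2$ be the set where the
symbol at the origin is the one of weight $s$. Then $h(\sZ_2)=H(s)$ and
$$
\sZ_2[E_2,q]\cong\sX_0\times\sB',
$$
where $\sB'$ is the Bernoulli shift with weights $(1-s,s/q,\dots,s/q)$. This
product is mixing and has entropy $h(\sX)$. By~\eqref{absorb} and
Proposition~\ref{stable},
$$
\sZ_1\times\sU\cong\sX\times\sU\cong\sX_0\times\sU\cong\sZ_2\times\sU .
$$
So Proposition~\ref{cancel} gives $\sX\cong\sX_0\times\sB'$.

Finally, Bernoulli $\mathbb Z$-shifts on finite alphabets with equal entropy
are finitarily isomorphic~\cite{KS1}. Applying such an isomorphism along every
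line parallel to the first axis gives $\sB'\cong\sB$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{class}]
An action has completely positive entropy exactly when $\sX_0$ is trivial, so
(1) follows from the theorem.

The theorem also gives sufficiency in (2). For necessity, the entropies agree,
so there is a finitary isomorphism $\sX_0\times\sB\to\sY_0\times\sB$. It
preserves Pinsker factors, so its first coordinate agrees almost everywhere
with $\psi(x_0)$ for some measurable isomorphism $\psi:\sX_0\to\sY_0$. Fixing a
typical point of $\sB$ and using Fubini's theorem shows that $\psi$ is
finitary. The same argument applies to $\psi^{-1}$.

For (3), it is enough to show that if $\sX_0$ and $\sY_0$ are measurably
isomorphic, then they are algebraically conjugate. We may assume that they are
non-trivial. Bhattacharya~\cite[Theorem~1.1]{B} proved that two zero-entropy
algebraic $\Zd$-actions, $d>1$, all of whose lower rank subactions have
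completely positive entropy, are measurably isomorphic only if they are
algebraically conjugate. For a mixing $\mathbb Z^2$-action, the non-trivial
lower rank subactions are generated by ergodic group automorphisms, and these
have completely positive entropy.
\end{proof}

\end{document}
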